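# Polynomial homological Dehn functions of universal lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all $k$ and $m$, the group $\mathrm{SL}_n(\mathbb Z[x_1,\dots,x_m])$ has polynomial homological Dehn functions up to degree $k$ once $n$ is large. The same holds with $\mathbb Z$ replaced by a ring of $S$-integers or a finite field. The proof combines a criterion for polynomial filling over an arbitrary finitely generated commutative ring with a version of Quillen's homotopy invariance theorem that has polynomial bounds.

## 1. Introduction and statement of results

Let $\Gamma$ be a group of type $\mathrm{FP}_k$, and fix a free resolution of $\mathbb Z$ that is finitely generated up to degree $k$. For $j\le k$, the *homological Dehn function* $\mathrm{FV}^j_\Gamma(v)$ is the largest $\ell^1$-norm needed to fill an integral $(j-1)$-cycle of norm at most $v$. Sauer and Weis [SW] treat polynomial bounds on these functions as a finiteness property, to be proved by homological algebra. Their main application is to $S$-arithmetic groups.

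For $S$-arithmetic groups the picture below the rank is now clear. Leuzinger and Young [LY2] settled the arithmetic case, and Bestvina–Eskin–Wortman [BEW] and Sauer–Weis obtained partial ranges in general. A recent preprint of Köhl [Kö] treats all $S$-arithmetic groups. These results ultimately rest on realizing the group as a lattice in a semisimple group, so they concern rings of Krull dimension one.

This paper deals with rings of arbitrary Krull dimension. The basic examples are Shalom's *universal lattices* $\mathrm{SL}_n(\mathbb Z[x_1,\dots,x_m])$ [Sh]. They are finitely generated for $n\ge3$ [Su] and finitely presented for large $n$ [RS]. We know of no bound on their higher Dehn functions in the literature.

### 1.1. Results and applications

**Theorem A.** *Let $A$ be $\mathbb Z$, a ring of $S$-integers in a number field, or a finite field. For all $k\ge2$ and $m\ge0$ there is $n_0$ such that, for $n\ge n_0$, the groups*
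$$\mathrm{SL}_n(A[x_1,\dots,x_m])\quad\text{and}\quad \mathrm{GL}_n(A[x_1,\dots,x_m])$$
*are of type $\mathrm{FP}_k$ and their functions $\mathrm{FV}^j$ are polynomially bounded for $2\le j\le k$.*

Some restriction on $n$ is necessary, since $\mathrm{SL}_n(\mathbb Z[x])$ is not of type $\mathrm{FP}_{n-1}$ [BMW]. We determine neither the optimal $n_0$ nor the degrees of the polynomials.

Matrices over a finitely generated commutative ring $R$ have a natural *size*, which records degrees and numbers of digits (Section 3). We say that $\mathrm{GL}_n(R)$ has *property $\mathsf P_k$* if it is of type $\mathrm{FP}_k$, its word length is polynomially bounded in the size, and $\mathrm{FV}^j$ is polynomially bounded for $2\le j\le k$. Theorem A follows from the arithmetic case and the next result, which is proved in Section 8.

**Theorem B.** *Let $A$ be a regular finitely generated commutative ring. If $\mathrm{GL}_n(A)$ has $\mathsf P_k$ for all large $n$, then so does $\mathrm{GL}_n(A[x_1,\dots,x_m])$.*

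Theorem B has two ingredients. Both concern the bar complex $C(B\Gamma)$ with trivial coefficients, in which the size of a chain is the total size of its simplices. We say that $\Gamma$ has *property $\mathsf B_k$* if the following holds for $1\le j\le k$. For each finite set $F$ of $(j-1)$-simplices there is a finite set $F'$ of $j$-simplices such that every $j$-chain $c$ with $\partial c$ supported in $F$ equals $c'+\partial y$, where $c'$ is supported in $F'$ and $y$ has size polynomial in that of $c$.

**Theorem C.** *Let $R$ be any finitely generated commutative ring and $k\geq1$. Then $\mathrm{GL}_n(R)$ has $\mathsf P_k$ for all large $n$ if and only if it has $\mathsf B_k$ for all large $n$.*

**Theorem D.** *Let $A$ be a regular finitely generated commutative ring and $R=A[x_1,\dots,x_m]$. For every $k$ and all large $n$, every $k$-cycle of the complex $C(B\mathrm{GL}_n(R))/C(B\mathrm{GL}_n(A))$ bounds a chain of polynomially bounded size.*

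Polynomial fillings are used by Bader and Sauer [BS] to compare ordinary cohomology with the polynomial cohomology of Connes–Moscovici [CM]. We obtain this comparison for universal lattices.

**Corollary.** *Let $\Gamma$ be one of the groups in Theorem A, acting linearly and isometrically on a Banach space $V$. Then $H^j_{\mathrm{pol}}(\Gamma;V)\to H^j(\Gamma;V)$ is bijective for $j\le k$.*

### 1.2. The framework

We replace a ring, a group or a category by its families of polynomially bounded size. These again form a ring, a group or a category, so the theorems of algebraic $K$-theory apply to them and yield polynomial bounds. This is a variant of the exact structure of [SW].

Two difficulties arise in the proof of Theorem D. First, dévissage requires filtrations of finite length, while ours have polynomial length. We collapse them by direct sums (Section 4). Similar summations occur in the $K$-theory of infinite products [Ca, KW].

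Second, $K$-theory produces fillings in $\mathrm{GL}_N$, where $N$ grows with the cycle. Lowering the rank one step at a time would have at least exponential cost. We lower it in $O(\log N)$ steps, each of which costs a constant factor (Section 5). Descents through logarithmically many scales are familiar from the geometric setting [Y1, Kö]. Ours takes place in a complex of unimodular vectors. It depends on a general position lemma that does not increase sizes, which is a quantitative form of the basic element method of Eisenbud–Evans [EE]. For effective forms of the Quillen–Suslin theorem over fields, see [C+].

Theorem C is modelled on the centrality of $K_2$. We show that the group acts trivially on the first obstruction to polynomial filling. To do so we place unipotent matrices in metabelian groups with polynomial fillings (Section 6). The finiteness properties of such groups have been studied through their actions on products of trees in [Å, BNW, KM].

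## 2. Sized chain complexes

In this section we express polynomial filling as the exactness of a chain complex.

### 2.1. Families

A *sized set* is a countable set $X$ with a function $|\cdot|\colon X\to[2,\infty)$. A map $f$ of sized sets is *polynomial* if $|f(x)|\le|x|^C$ for some $C$. We size subsets by restriction, finite products by sums, and quotients by infima. The free abelian group $\mathbb Z[X]$ has size $|\sum a_xx|=2+\sum|a_x||x|$. A homomorphism between such groups is polynomial if it is polynomial on the basis.

For a sized set $I$, let $X(I)$ be the set of polynomial maps $I\to X$. We call its elements *families*.

Let $C$ be a bounded below complex of groups $\mathbb Z[X_j]$ with polynomial differentials. It is *polynomially exact* in degree $j$ if $H_j(C(I))=0$ for all $I$. Taking for $I$ the set of all $j$-cycles, we see that this means that every $j$-cycle has a filling of polynomial size. If this holds for all $j\le k$, then filling basis elements inductively gives a polynomial chain contraction in degrees $\le k$.

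For a sized simplicial or semi-simplicial set $X$, let $C(X)$ be its unnormalized chain complex. One must distinguish $C(X(I))$ from $C(X)(I)$. The former involves chains with boundedly many simplices, the latter chains with polynomially many.

**Lemma 2.1.** *Let $f\colon Y\to X$ be a polynomial (semi-)simplicial map, and let $K(I)$ be the mapping cone of $C(Y(I))\to C(X(I))$. Suppose that $H_j(K(I))=0$ for all $j\le k$ and all $I$. Then $K(I)$ has a contraction in degrees $\le k$ that is natural in $I$. Moreover, the cone of $C(Y)\to C(X)$ is polynomially exact in degrees $\le k$.*

*Proof.* The functor $K_j(I)=\mathbb Z[X_j(I)]\oplus\mathbb Z[Y_{j-1}(I)]$ is free on the identity maps of $X_j$ and $Y_{j-1}$. The method of acyclic models gives the natural contraction. Its values on these identity maps are finite linear combinations of polynomial maps. Hence the contraction for a one-point set $I$ is polynomial. ∎

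### 2.2. Filling in groups

A *sized group* is a group with a size for which multiplication and inversion are polynomial. It is *proper* if sets of bounded size are finite. Let $EG$ be the simplicial set of tuples in $G$, and let $BG=G\backslash EG$.

For a polynomial homomorphism $H\to G$ put
$$C(G,H)=\mathbb ZG\otimes_{\mathbb ZH}C(EH).$$
In degree $j$ it has the sized basis $G\times H^j$. A family of chains has *finite mesh* if all its members are supported in one finite union of $G$-orbits. Let $U(G,H)$ be the quotient of $C(G,H)(I)$ by the families of finite mesh, and put $U(G)=U(G,G)$. Statements about these complexes are meant for all $I$.

**Definition 2.2.** A proper sized group $G$ has $\mathsf P_k$ if $H_jU(G)=0$ for $j\le k$. It has $\mathsf B_k$ if $H_jU(1,G)=0$ for $j\le k$.

The second condition is the one in the introduction. For the first, see Lemma 2.4. Property $\mathsf P_0$ always holds.

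For two families of chains in $EG$, write $z\sim z'$ if $z-z'$ is the boundary of a family of finite mesh. Coning contracts $EG$ polynomially. So for $j\ge1$ the boundary map identifies $H_jU(G)$ with the finite mesh families of reduced $(j-1)$-cycles modulo $\sim$.

**Lemma 2.3.** *Suppose that $H$ has $\mathsf P_k$. There are equivariant polynomial maps $h\colon C_j(EH)\to C_{j+1}(EH)$, for $j\le k$, such that in these degrees the image of $1-\partial h-h\partial$ is supported in finitely many orbits. Consequently $H_jU(G,H)=0$ for $j\le k$ and every polynomial homomorphism $H\to G$. In particular, $\mathsf P_k$ implies $\mathsf B_k$.*

*Proof.* Suppose that $h$ is defined below degree $j$. The chains $\sigma-h\partial\sigma$, indexed by the simplices $\sigma=(1,g_1,\dots,g_j)$, form a cycle of $U(H)$. Define $h\sigma$ by filling this cycle, and extend equivariantly. Equivariant maps preserve finite mesh, so $h$ induces a contraction of $U(G,H)$ in degrees $\le k$. ∎

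**Lemma 2.4.** *Let $G$ be a proper sized group in which products of $l$ elements of any fixed finite set have size polynomial in $l$. For $k\ge1$, the group $G$ has $\mathsf P_k$ if and only if it is of type $\mathrm{FP}_k$, its word length is polynomial in the size, and $\mathrm{FV}^j_G$ is polynomially bounded for $2\le j\le k$.*

*Proof.* A filling of $(g)-(1)$ contains a path from $1$ to $g$. So $\mathsf P_1$ says that $G$ is finitely generated with word length polynomial in the size. Assume this. Property $\mathsf P_k$ implies that the Rips complexes of $G$ are essentially $(k-1)$-acyclic. Then $G$ is of type $\mathrm{FP}_k$ by Brown's criterion [Br].

Now let $L\to\mathbb Z$ be a free resolution that is finitely generated up to degree $k$. An equivariant map is polynomial on finitely many orbits. Hence an equivariant chain homotopy equivalence $L\simeq C(EG)$ shows that $\mathsf P_k$ is equivalent to polynomial exactness of $L\to\mathbb Z$ below degree $k$. This says that the weighted filling functions are polynomial up to degree $k$. By [SW, Proposition 5.8], the weighted and unweighted filling functions in degrees $\ge2$ are polynomial simultaneously. ∎

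### 2.3. A combination result

The last assertion of the next lemma is a form of [SW, Theorem A].

**Lemma 2.5.** *Let $G$ be a proper sized group and $k\ge1$. Let $W_k\to\dots\to W_0\to\mathbb Z$ be a complex of $\mathbb ZG$-modules that is polynomially exact below degree $k$. Assume that each $W_p$ is a finite sum of modules $\mathbb Z[G/G_w]$, and that the groups $G_w$ occurring for $p\ge1$ have $\mathsf P_{k-1}$.*

*Then every finite mesh family $(z_i)$ of reduced $(k-1)$-cycles in $EG$ satisfies*
$$z_i\sim\sum_a g_{ia}z_{ia}.$$
*Here the $z_{ia}$ form a finite mesh family of reduced cycles in the groups $G_w$ occurring for $p=0$, and $\sum_a(|g_{ia}|+|z_{ia}|)$ is polynomial in $|i|$. If these groups have $\mathsf P_k$, then so does $G$.*

*Proof.* Consider the double complex of families in $W_p\otimes C_q(EG)$, modulo those supported in finitely many orbits. Since $G$ acts freely on $EG$, a polynomial contraction of $W$ gives an equivariant polynomial contraction of each augmented row for $p<k$. So the total homology surjects onto $H_jU(G)$ for $j\le k$.

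Choosing coset representatives of least size gives a polynomial $G_w$-equivariant retraction $G\to G_w$. Together with the prism homotopy, it shows that column $p$ is chain homotopy equivalent to $\bigoplus_wU(G,G_w)$. By Lemma 2.3 the columns with $p\ge1$ are exact in degrees $\le k-1$. Hence the homology of column $0$ surjects onto $H_jU(G)$ for $j\le k$. Taking boundaries gives the first assertion, and Lemma 2.3 gives the second. ∎

## 3. Effective algebra over finitely generated rings

Let $R=\mathbb Z[y_1,\dots,y_d]/\mathfrak a$ be a nonzero ring. For a nonzero matrix $M$ over $\mathbb Z[y]$, let $\|M\|$ be the largest degree of an entry plus the logarithm of the sum of the absolute values of all coefficients. Put $\|0\|=0$. For a matrix over $R$, take the minimum over all lifts. Then
$$\|MM'\|\le\|M\|+\|M'\|.$$
The *size* of $M$ is $2+\|M\|$ plus its numbers of rows and columns. Ring homomorphisms induce polynomial maps on matrices, so the choice of generators does not matter. Elements of finitely generated modules are sized by their coefficient vectors.

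Write $\Gamma_n(R)=\mathrm{GL}_n(R)$, and size $g\in\Gamma_n(R)$ by the pair $(g,g^{-1})$. On $\Gamma_\infty(R)=\bigcup_n\Gamma_n(R)$ take the least size over all $n$. Constants may depend on the ring, but never on a rank denoted by $N$.

### 3.1. Linear equations and minimal primes

We use Aschenbrenner's bounds [As, Theorems A and B]. Fix the number of variables. If an equation $\sum f_iv_i=f_0$ over $\mathbb Z[y]$ is solvable, it has a solution whose degree is polynomial in the degrees and logarithmic heights of the $f_i$. The solutions of $\sum f_iv_i=0$ are generated in degree polynomial in the degrees of the $f_i$. The latter bound also holds uniformly over all fields, by Hermann's method [As, §3].

**Lemma 3.1.**

1. *A solvable linear system $Mv=b$ over $R$ has a solution of size polynomial in $|M|+|b|$.*
2. *The kernel of $M$ is spanned by the columns of a matrix of size polynomial in $|M|$.*
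3. *An ideal generated by elements $f$ with $\|f\|\le S$, where $S\ge2$, has at most $S^C$ minimal primes.*

*Proof.* By adjoining generators of $\mathfrak a$ we may assume that $R=\mathbb Z[y]$.

Given a system with $r$ rows, multiply row $i$ by $s^it^{r-i}$, with two new variables, and add the rows. Setting $s=t=0$ maps the solutions of this single equation onto the solutions of the system. So the degree bounds above hold for systems. Once degrees are bounded, the coefficients satisfy a linear system over $\mathbb Z$ of polynomial dimension and bit length. Such a system has a kernel basis, and a solution if it is solvable, of polynomial bit length. This proves (1) and (2).

For (3), let $J=(f_i)$. By Bézout's inequality [He], $J$ has at most $S^d$ minimal primes of each residue characteristic. Characteristic $p>0$ occurs only if $R/J$ has $p$-torsion.

Let $D$ be the degree bound for syzygies over fields. Consider the integer matrix of the map $(v_i)\mapsto\sum f_iv_i$ on tuples of degree $\le D$. It has polynomially many rows. So a nonzero minor $\Delta$ of maximal order has polynomial bit length. If $p\nmid\Delta$, every syzygy of the $f_i$ modulo $p$ lifts to $\mathbb Z[y]$. Then $pg=\sum f_iv_i$ implies $g\in J$: subtract a lifted syzygy and divide by $p$. Thus only polynomially many characteristics occur. ∎

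### 3.2. General position

A *frame* in a finitely generated projective module is a finite subset that is linearly independent over every residue field. Equivalently, it is a basis of a direct summand. The *corank* of a frame $F\subset R^N$ is $N-\#F$. It is essential that the same bound $S$ occurs in the hypothesis and the conclusion of the next lemma.

**Lemma 3.2.** *For every $L$ there are constants $a(L)$ and $C$ with the following property. Let $S\ge CN^2$. Let $F_1,\dots,F_L\subset R^N$ be frames of corank at least $a(L)$, all of whose vectors satisfy $\|\cdot\|\le S$. Then there is a vector $v\notin\bigcup F_i$ with $\|v\|\le S$ and first coordinate $1$ such that every $F_i\cup\{v\}$ is a frame.*

*Proof.* Choose an integer $c\ge2$ with $3L\sum_{q\ge2}q^{d-c/2}<1/2$. For a prime $\mathfrak p$ put $\theta(\mathfrak p)=2c(1+\dim R/\mathfrak p)$, and let $a(L)=2c(d+2)$.

For an $N\times u$ matrix $w$, let $\rho_i(\mathfrak p)$ be the dimension of the span of its columns in $(R^N/\langle F_i\rangle)\otimes\kappa(\mathfrak p)$. We decrease $u$ while preserving
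$$\rho_i(\mathfrak p)\ge\min(u,\theta(\mathfrak p))\quad\text{for all }i\text{ and }\mathfrak p.\tag{3.1}$$
This holds for the identity matrix. If $u>c$, let $u'$ be the largest odd multiple of $c$ below $u$, so that $u-u'\le2c$. We replace $w$ by
$$w'=w\begin{pmatrix}1_{u'}\\ \lambda\end{pmatrix}.$$
The entries of $\lambda$ are independent random polynomials of degree $\le D$, with coefficients uniform in $\{0,\dots,2^D-1\}$. We claim that, if $\|w\|\le S$, then $w'$ satisfies (3.1) with positive probability for some $D=O(\log S)$.

*Critical primes.* Passing to $w'$ lowers each rank by at most $u-u'$. So only pairs $(i,\mathfrak p)$ with $\rho_i(\mathfrak p)<\min(u,\theta(\mathfrak p)+2c)$ matter. Call these pairs critical. For such a pair, (3.1) gives $\rho_i(\mathfrak q)>\rho_i(\mathfrak p)$ for all $\mathfrak q\subsetneq\mathfrak p$. Thus $\mathfrak p$ is minimal over an ideal of minors of the matrix $(F_i\mid w)$. By Lemma 3.1(3) there are at most $S^{C_1}$ critical pairs.

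*One random entry.* Let $\beta$ be the largest probability with which an entry of $\lambda$ takes a given value in $\kappa=\kappa(\mathfrak p)$. Then
$$\beta\le\max\bigl(2^{-D/2},\ \#(R/\mathfrak p)^{-1/2}\bigr).\tag{3.2}$$
If the characteristic is zero or at least $2^D$, this follows by varying the constant coefficient. In characteristic $p<2^D$, each coefficient has a given residue with probability at most $p^{-1/2}$. Moreover, the monomials of degree $\le D$ span a subspace of $R/\mathfrak p$ of dimension at least $\min(D,\dim_{\mathbb F_p}R/\mathfrak p)$. This proves (3.2).

*One critical pair.* At a critical pair we have $\rho_i(\mathfrak p)\ge\theta=\theta(\mathfrak p)$. Project the span of $w$ onto a space $V$ of dimension $\theta$, and write the resulting surjection as $(M_0\ M_1)\colon\kappa^{u'}\oplus\kappa^{u-u'}\to V$. It suffices that $M_0+M_1\lambda$ have full rank.

Put $V_1=\operatorname{im}M_1$ and $K=M_0^{-1}(V_1)$. The induced map $\kappa^{u'}/K\to V/V_1$ is bijective, so we need the restriction $K\to V_1$ to have full rank. The dimensions of $K$ and $V_1$ differ by $|u'-\theta|\ge c$. Choose columns of $M_1$ that form a basis of $V_1$, and standard coordinates that restrict to a coordinate system on $K$. These choices select a submatrix of $\lambda$. If we condition on the other entries, the matrix of $K\to V_1$ is this submatrix plus a constant.

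A random vector of length $q$ with such entries lies in a given subspace of dimension $t$ with probability at most $\beta^{q-t}$. Reveal the rows or the columns, whichever are longer, one at a time. The probability of failure is then at most $\beta^{c+1}/(1-\beta)\le3\beta^c$.

*Conclusion.* At most $q^d$ primes have $\#(R/\mathfrak p)=q$. So the total probability of failure is at most
$$3S^{C_1}2^{-cD/2}+3L\sum_{q\ge2}q^{d-c/2},$$
which is less than $1$ for some $D=O(\log S)$. This proves the claim.

Each step increases $\|w\|$ by $O(\log S)$, and there are at most $N$ steps. Hence $\|w\|\le S$ holds throughout if $C$ is large. At the end $u=c$, and (3.1) says that the columns of $w$ are independent modulo every $F_i$ at every prime. The top block of $w$ is an identity matrix. Take the first column as $v$. ∎

**Corollary 3.3.**

1. *The rings $R(I)$ have stable rank at most $a(1)$.*
2. *Every ordered frame $F\subset R^N$ of corank at least $a(2)$ is mapped to a list of standard basis vectors by an element of $\Gamma_N(R)$ of size polynomial in $N+|F|$.*

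*Proof.* For (1), let $r$ be a unimodular vector of length $a(1)+1$. Apply Lemma 3.2 to $\{r\}$. Then $(r_j-v_jr_1)_{j\ge2}$ is unimodular, with a witness of polynomial size by Lemma 3.1(1). So the stable range condition holds for families.

For (2), consider $F$ and a standard frame of the same length. Choose a vector extending both, and substitute it for the first member of each. Continue with the second members, and so on, until the frames agree. By Lemma 3.2 all chosen vectors obey one polynomial bound.

The substitution of $v'$ for $v$ is realized by the involution $x\mapsto x+(\varphi(x)-\varphi'(x))(v'-v)$. Here $\varphi$ and $\varphi'$ are functionals dual to $v$ and $v'$ with respect to the enlarged frame. They have polynomial size by Lemma 3.1(1). A product of $2N$ such involutions has polynomial size by subadditivity. ∎

### 3.3. Stability in bounded rank

Let $\mathrm{Aff}_{n,e}(R)=\operatorname{Hom}(R^n,R^e)\rtimes\Gamma_n(R)$ be the subgroup of $\Gamma_{n+e}(R)$ fixing the last $e$ basis vectors. Let $W_n(R)$ be the semi-simplicial set of split unimodular sequences. In the degrees we use, its set of $p$-simplices is $\Gamma_n(R)/\Gamma_{n-p-1}(R)$.

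We need the following known facts. Let $R'$ be a commutative ring of stable rank at most $s$, and let $n$ be large in terms of $s$ and $k$ only.

- The space $W_n(R')$ is $k$-connected. The groups $H_j(\Gamma_n(R');F(R'^n))$ are stable for $j\le k$ and all coefficient systems $F$ of degree at most $k$ ([vdK], [RW, Theorem A and §5.3]).
- The elementary subgroup $E_n(R')$ contains all commutators, and $\Gamma_n(R')=E_n(R')\Gamma_s(R')$ [Va].

In addition, for every ring the inclusion $\Gamma_\infty\to\mathrm{Aff}_{\infty,e}$ is an isomorphism on integral homology [Q2].

The functor $V\mapsto H_q(\operatorname{Hom}(V,R'^e);\mathbb Z)$ has degree at most $q$, whatever $e$ is. So the Hochschild–Serre spectral sequence gives stability for the affine groups. It follows that $\Gamma_n(R')\to\mathrm{Aff}_{n,e}(R')$ is a homology isomorphism in a range independent of $e$. We apply all this to $R'=R(I)$, using Corollary 3.3(1). Lemma 2.1 then gives the following.

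**Proposition 3.4.** *For every $k$ and all large $n$, the augmented complex $C(W_n(R))\to\mathbb Z$ is polynomially exact in degrees $\le k$. Moreover, the inclusions of $\Gamma_n(R)$ in $\Gamma_{n+1}(R)$ and in every $\mathrm{Aff}_{n,e}(R)$ induce isomorphisms on $H_j(C(B-)(I))$ for $j\le k$ and all $I$.*

## 4. Homotopy invariance in unbounded rank

In this section and the next, $A$ is regular and finitely generated, and $R=A[x_1,\dots,x_m]$. We follow Quillen's proof of homotopy invariance [Q1, §6]. His additivity, resolution and localization theorems hold for all exact or abelian categories, and we use them as they stand. Dévissage needs a new argument.

### 4.1. Categories of families

Let $\mathcal M_R$ be the category whose objects are matrices over $R$, standing for their cokernels, and whose morphisms are module homomorphisms. A morphism is sized by its source, its target and a representing matrix.

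By Lemma 3.1, kernels, cokernels and factorizations through them have polynomial size. So do inverses of isomorphisms and splittings of split surjections. Therefore the category $\mathcal M_R(I)$ of families is abelian, and exactness in it is tested at each index.

Let $B=A[x_1,\dots,x_m,z]$, with all variables in degree one. Define $\mathcal G_B$ in the same way from nonnegatively graded modules, including the degrees of generators and relations in the size. We also have $\mathcal G_{B/z}$ and $\mathcal G_A$.

Let $\mathcal B\subset\mathcal N\subset\mathcal G_B$ consist of the modules killed by $z$ and by a power of $z$, respectively. Then $\mathcal N$ is the kernel of the exact functor $M\mapsto M/(z-1)M$ to $\mathcal M_R$. If $M\in\mathcal N$, then $z^LM=0$ with $L$ polynomial in $|M|$. Indeed, after setting $z=1$ we can express the generators through the relations by Lemma 3.1(1), and then homogenize.

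### 4.2. Dévissage of polynomial length

**Lemma 4.1.** *For every $I$, the inclusion $\mathcal B(I)\to\mathcal N(I)$ induces an equivalence on $K$-theory.*

*Proof.* Let $Y\to X$ be the map of nerves of the $Q$-constructions $Q\mathcal B\to Q\mathcal N$, with morphisms sized by representing spans. Then $Y(I)$ and $X(I)$ are the nerves of $Q(\mathcal B(I))$ and $Q(\mathcal N(I))$.

*Step 1: the cone of $C(Y)\to C(X)$ is polynomially exact.* As in the proof of Quillen's Theorem A, form the double complex spanned by the strings
$$b_0\to\dots\to b_p\to M^0\to\dots\to M^q$$
in $Q\mathcal N$ with all $b_i\in\mathcal B$. Its augmentation to $C(Y)$ is contracted polynomially by inserting the identity of $b_p$.

The fibres of its augmentation to $C(X)$ are the nerves of the categories $Q\mathcal B/M$, where $M=M^0$. Such a category is a preordered set. It is equivalent to the poset of layers $M_0\subset M_1\subset M$ with $zM_1\subset M_0$. Consider the monotone maps
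$$r_l(M_0,M_1)=(M_0\cap z^lM,\ M_1\cap z^lM),\qquad s_l(M_0,M_1)=(M_0\cap z^{l+1}M,\ M_1\cap z^lM).$$
We have $r_l\le s_l\ge r_{l+1}$. The map $r_0$ is the identity and $r_L$ is constant. By Lemma 3.1 all these layers have presentations of polynomial size, uniformly for $l\le L$. Since $L$ is polynomial, the resulting contractions of the fibres are polynomial.

Thus both augmentations are quasi-isomorphisms on families. Comparison with the same double complex for the identity of $Q\mathcal N$ completes Step 1.

*Step 2: from polynomially many simplices to boundedly many.* Let $K(I)$ be the cone in Lemma 2.1. Assume inductively that it is exact below degree $j$ for all $I$, and put $G(I)=H_j(K(I))$. The map $Y(I)\to X(I)$ is an infinite loop map of connected spaces. So the Hurewicz theorem identifies $G(I)$ with the relative $K$-group $\pi_j(X(I),Y(I))$. We must show that it vanishes.

Call a map $p\colon J\to I$ *small* if $\#p^{-1}(i)$ is polynomial in $|i|$, and pull the size back to $J$. Direct sum over the fibres is an exact functor, so it induces $p_*\colon G(J)\to G(I)$. This construction is compatible with bijections over $I$, and $\mathrm{id}_*$ is the identity. Since $K$-theory preserves finite products, a decomposition $J=J'\sqcup J''$ gives
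$$p_*x=(p|_{J'})_*(x|_{J'})+(p|_{J''})_*(x|_{J''}).$$

Lemma 2.1 provides a natural contraction $h$ below degree $j$. So $\varphi(c)=[c-h\partial c]$ defines a natural homomorphism $K_j(I)\to G(I)$ that sends each cycle to its class.

For $c\in K(J)$, let $p_!c$ be the family $i\mapsto\sum_{p(a)=i}c(a)$ in the cone of $C(Y)\to C(X)$. Every family in this cone is a finite sum of terms $\pm p_!\sigma$, where $p$ is small and $\sigma$ is a simplex of $X(J)$ or $Y(J)$. In degree $j$ define
$$\Phi\Bigl(\sum\pm p_!\sigma\Bigr)=\sum\pm p_*\varphi(\sigma)\in G(I).$$
To see that this is well defined, suppose that the sum on the left is zero. Collect the terms of equal sign and type by disjoint union. The positive and negative terms are then matched by bijections over $I$, so the sum on the right is zero too.

We have $\Phi(p_!c)=p_*\varphi(c)$. Hence $\Phi$ kills the boundaries of all families, and it sends each cycle of $K_j(I)$ to its class. By Step 1, every such cycle is the boundary of a family. Thus $G(I)=0$. ∎

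### 4.3. The stable comparison

**Theorem 4.2.** *The complex $C(B\Gamma_\infty(R))/C(B\Gamma_\infty(A))$ is polynomially exact in all degrees.*

*Proof.* Fix $I$. In this proof all categories are categories of $I$-families. Our rings have finite global dimension. By the resolution theorem we may therefore restrict to families of projective modules whenever convenient.

We first show that base change $K_*(\mathcal G_A)\to K_*(\mathcal G_B)$ is bijective. The functor $P\mapsto\bar P=A\otimes_BP$ gives a left inverse. Let $F_lP$ be the submodule generated in degrees $\le l$. On graded projective modules, $F_l$ is exact and $F_lP/F_{l-1}P\cong B\otimes_A\bar P_l$ naturally.

Fix a polynomially bounded function $L\colon I\to\mathbb N$. On the families generated in degrees $\le L$ there is a single exact sequence of exact functors
$$0\to\bigoplus_{l<L}F_lP\to\bigoplus_{l\le L}F_lP\to B\otimes_A\bar P\to0,$$
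built from the inclusions $F_{l-1}P\to F_lP$. Since $F_LP=P$, additivity shows that $P$ and $B\otimes_A\bar P$ induce the same map on $K$-groups. Passing to the directed union over $L$ proves the claim. The same argument applies to $B/z$.

Next, setting $z=1$ gives an equivalence $\mathcal G_B/\mathcal N\simeq\mathcal M_R$. Indeed, presentations can be homogenized. A morphism between dehomogenizations lifts to a graded morphism $M(-l)\to M'$ with $l$ polynomial, and $z^l\colon M(-l)\to M$ is invertible in the quotient category. Localization and Lemma 4.1 now give an exact sequence
$$K_j(\mathcal G_A)\to K_j(\mathcal M_R)\to K_{j-1}(\mathcal G_A)\xrightarrow{\,1-\tau\,}K_{j-1}(\mathcal G_A).$$
Here $\tau$ raises degrees by one, and the last map is computed from $0\to B(-1)\to B\to B/z\to0$.

The map $1-\tau$ is injective. To see this, let $\Sigma_LV$ be the part of $\bigoplus_{l=0}^L\tau^lV$ in degrees $\le L$. On families concentrated in degrees $\le L$ we have $\Sigma_L\cong\mathrm{id}\oplus\Sigma_L\tau$. So $(\Sigma_L)_*(1-\tau)x=x$ for each class $x$ and a suitable $L$.

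Hence $K_j(\mathcal G_A)\to K_j(\mathcal M_R)$ is onto. It factors through $K_j(\mathcal M_A)$. The retraction $R\to A$ shows that base change is also injective on the $K$-theory of projective families. So it is an equivalence.

Exact sequences of projective families split, and the free families are cofinal. By the group completion and "$+=Q$" theorems [Gr], the base component of the $K$-theory space has the homology of the colimit of the automorphism groups of free families. This colimit is $\Gamma_\infty(R)(I)$. Thus $\Gamma_\infty(A)(I)\to\Gamma_\infty(R)(I)$ is a homology isomorphism for every $I$. Now apply Lemma 2.1. ∎

## 5. Descent to bounded rank

We now transport the fillings of Theorem 4.2 to a fixed rank.

### 5.1. Complexes of frames

Let $K(c,\delta)$ be the simplicial set whose simplices are the tuples $\sigma$ of frames in $R^N$ of corank $c$ such that the intersection $\bigcap\sigma$ has corank at most $c+\delta$. The next proposition holds for every finitely generated ring, so also for $A$.

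**Proposition 5.1.** *Let $\kappa\ge1$ and $\varepsilon=1/(8\kappa^2)$. For every sufficiently large $c$ there is $C$ such that the following holds for all $N\ge c$ and $0\le j<\kappa$. Every reduced $j$-cycle $z$ in $K(c,j\kappa\varepsilon c)$ bounds a chain in $K(c,(j+1)\kappa\varepsilon c)$ of size at most $(N+|z|)^C$.*

*Proof.* Let $S$ be the maximum of $|z|$ and a large constant times $N^2$. We use only vectors with $\|v\|\le S$, and fix a total order on them. It suffices to find a filling whose $\ell^1$-norm is at most $N^C$ times that of $z$.

Put $c_0=c$ and $c_{l+1}=\min(N,\lfloor5c_l/4\rfloor)$. We reach $c_l=N$ after $O(\log N)$ steps. At that level the only frame is the empty one. Write $K_l^p=K(c_l,p\varepsilon c_l)$.

*Local fillings.* Let $\zeta$ be a reduced cycle in $K_l^p$ whose dimension and $\ell^1$-norm are bounded in terms of $\kappa$. Suppose that all its vertices contain a frame $J$ of corank $c_l+e$, where $e\le c_l/2$. We claim that, for large $c$, the cycle $\zeta$ bounds a chain in $K_l^{p+1}$ whose vertices contain $J$ and whose norm is bounded in terms of $\kappa$.

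The cycle has boundedly many vertices $F$. Applying Lemma 3.2 $e$ times, we find new vectors $g_1,\dots,g_e$ such that each $F\cup\{g_1,\dots,g_e\}$ is a frame. This is possible because all coranks stay at least $c/2$. For $0\le t\le e$, obtain $F^t$ from $F$ by replacing the first $t$ elements of $F\setminus J$ with $g_1,\dots,g_t$. Then $F^0=F$, and $F^e$ does not depend on $F$.

Let $\sigma$ be a simplex of $\zeta$, and let $t\le t'\le t+\varepsilon c_l$. The elements of $\bigcap\sigma\setminus J$ that are removed from some $F^{t'}$, with $F\in\sigma$, form an initial segment of length at most $t'$. On the other hand, all $F^t$ and $F^{t'}$ contain $g_1,\dots,g_t$. So the prism between $\sigma^t$ and $\sigma^{t'}$ lies in $K_l^{p+1}$. If $\varepsilon c\ge1$, at most $1/\varepsilon$ such prisms carry $\zeta$ to a cycle on a single vertex. This proves the claim.

*Passing between levels.* Deleting the first $c_{l+1}-c_l$ vectors of each frame defines a simplicial map $\pi_l\colon K_l^p\to K_{l+1}^p$, by the same initial segment argument. In the other direction we construct a chain map
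$$\psi_l\colon C_i(K_{l+1}^{\kappa^2})\to C_i(K_l^i),\qquad i\le\kappa,$$
such that all vertices of $\psi_l\sigma$ contain $\bigcap\sigma$. On vertices, extend frames by Lemma 3.2. On higher simplices, fill $\psi_l\partial\sigma$ locally with $J=\bigcap\sigma$. This is allowed because $J$ has corank at most $\frac98\cdot\frac54c_l<\frac32c_l$.

Put $p=j\kappa$. Filling the cycles $\sigma-\psi_l\pi_l\sigma-h_l\partial\sigma$ locally with $J=\bigcap\pi_l\sigma$, we obtain inductively
$$h_l\colon C_i(K_l^p)\to C_{i+1}(K_l^{p+i+1}),\qquad i\le j,$$
with $\partial h_l+h_l\partial=1-\psi_l\pi_l$. The $\ell^1$-operator norms of $\psi_l$ and $h_l$ are bounded in terms of $\kappa$ alone.

Iteration gives
$$z=\partial\bigl(h_0z+\psi_0h_1\pi_0z+\psi_0\psi_1h_2\pi_1\pi_0z+\cdots\bigr),$$
where the final term uses the contraction of the one-vertex complex at the last level. This filling lies in $K_0^{p+\kappa}$. There are $O(\log N)$ levels, so its norm satisfies the required bound. ∎

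### 5.2. Proof of Theorem D

Let $D$ be a sized complex that depends functorially on the ring. The retraction $R\to A$ splits the map $D(A)\to D(R)$. We write $\mathcal H_j(D)$ for the homology of the families in $D(R)/D(A)$. For a group $G$ we abbreviate $\mathcal H_j(C(BG))$ to $\mathcal H_j(G)$.

We prove by induction on $k$ that $\mathcal H_k(\Gamma_n)=0$ for large $n$. The case $k=0$ is clear. Choose $c$ so large that the induction hypothesis and Proposition 3.4 apply in all ranks $\ge c$. We also require that Corollary 3.3(2) and Proposition 5.1, with $\kappa=k+1$, apply in corank $c$ over both $A$ and $R$.

*A complex of bounded rank.* Consider the modules $R^N/\langle F\rangle$, where $N$ is arbitrary and $F$ is a frame of corank in $[c,2c]$. Let $D_{p,q}$ be freely generated by the data
$$V_0\cong\dots\cong V_q,\qquad E_1\subseteq\dots\subseteq E_p\subset V_0.$$
Here the $V_i$ are such modules, the isomorphisms are specified, and the $E_i$ are frames with $\operatorname{rank}V_0-\#E_p\ge c$. All data are sized by representing matrices.

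In the $q$-direction we use the nerve differential, transporting frames along the isomorphisms. In the $p$-direction, the face $d_i$ omits $E_i$ for $i\ge1$. The face $d_0$ divides the modules by $\langle E_1\rangle$ and retains the frames $E_i\setminus E_1$ for $i\geq2$. This double complex resembles Goncharov's bi-Grassmannian complex [Go].

Each column is the chain complex of a groupoid. By Corollary 3.3(2), each object has an isomorphism of polynomial size to one of finitely many standard objects. So the column is polynomially chain homotopy equivalent to a finite sum of bar complexes of groups $G=\mathrm{Aff}_{r,e}\rtimes\Sigma$. Here $r\ge c$, $e=\#E_p$, and $\Sigma$ is a group of permutations of the frame.

The families in $C(EG)_{\mathrm{Aff}_{r,e}}$ form a complex of induced $\Sigma$-modules, whose coinvariants are the families in $C(BG)$. This gives a spectral sequence
$$H_i(\Sigma;\mathcal H_j(\mathrm{Aff}_{r,e}))\Rightarrow\mathcal H_{i+j}(G).$$
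By Proposition 3.4 and induction, $\mathcal H_j(G)=0$ for $j<k$, and $\mathcal H_k(\Gamma_r)\to\mathcal H_k(G)$ is onto.

It follows that $\mathcal H_k(D)$ is the cokernel of $d_0-d_1$ from column $1$ to column $0$. Column $0$ contributes $\bigoplus_{r=c}^{2c}\mathcal H_k(\Gamma_r)$. On the subgroup $\Gamma_r$ in column $1$, the two faces are the identity of $\Gamma_r$ and the inclusion in $\Gamma_{r+e}$. So the sum of the stabilization maps descends to a homomorphism $\mathcal H_k(D)\to\mathcal H_k(\Gamma_{2c})$. By Proposition 3.4,
$$\mathcal H_k(\Gamma_c)\to\mathcal H_k(D)\quad\text{is injective.}\tag{5.1}$$

*A map from large rank.* Let $F_*=\{e_{c+1},\dots,e_N\}\subset R^N$. We construct a $\Gamma_N(R)$-equivariant chain map
$$\alpha\colon C_j(E\Gamma_N(R))\to C_j(K(c,j\kappa\varepsilon c)),\qquad j\le k+1,$$
inductively on the simplices $\sigma=(1,g_1,\dots,g_j)$. If all $g_i$ lie in $\Gamma_c(R)$, put $\alpha\sigma=(F_*,\dots,F_*)$. Otherwise fill $\alpha\partial\sigma$ by Proposition 5.1, working over $A$ if all $g_i$ lie in $\Gamma_N(A)$. The size of $\alpha\sigma$ is polynomial in $N+|\sigma|$.

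Let $\mathcal F_N$ be the nerve of the poset of frames in $R^N$ of corank in $[c,2c]$. Barycentric subdivision, followed by $\sigma\mapsto\bigcap\sigma$, turns $\alpha$ into an equivariant chain map $\alpha'$ to $C(\mathcal F_N)$. There is also a polynomial chain map
$$\Psi\colon C(E\Gamma_N(R))\otimes_{\Gamma_N(R)}C(\mathcal F_N)\to D.$$
It sends $(g_0,\dots,g_q)\otimes(F_0\subseteq\dots\subseteq F_p)$ to the modules $V_i=R^N/\langle g_i^{-1}F_0\rangle$, with the isomorphisms induced by $g_{i+1}^{-1}g_i$ and the frames $E_j=g_0^{-1}(F_j\setminus F_0)$.

Composing the Alexander–Whitney diagonal, $1\otimes\alpha'$ and $\Psi$ gives chain maps
$$\Phi_N\colon C(B\Gamma_N(R))\to D(R)$$
in degrees $\le k+1$. They are polynomial uniformly in $N$, and they send chains over $A$ into $D(A)$. On $B\Gamma_c(R)$ the map $\alpha'$ is supported at the single vertex $F_*$. So there $\Phi_N$ is polynomially homotopic, uniformly in $N$, to the inclusion in column $0$.

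Now let $z$ be a family representing a class in $\mathcal H_k(\Gamma_c)$. By Theorem 4.2 we have $z_i=\partial y_i+z_i'$, where $y_i$ lies in $B\Gamma_{N_i}(R)$ and $z_i'$ lies in $B\Gamma_{N_i}(A)$. The ranks $N_i$ and the sizes of these chains are polynomial in $|i|$. Applying $\Phi_{N_i}$ shows that $z$ vanishes in $\mathcal H_k(D)$. By (5.1), $\mathcal H_k(\Gamma_c)=0$. Proposition 3.4 gives the same for all $n\ge c$. ∎

## 6. Metabelian groups with polynomial fillings

In this section we construct the auxiliary groups needed for Theorem C.

### 6.1. A finite extension with many units

Fix $k\ge1$. Let $\mathfrak o$ be the ring of integers of a totally real field of degree $k+2$, and let $Q_0$ be its group of totally positive units. Put
$$f_1=u,\qquad f_{i+1}=f_1\cdots f_i+1,\qquad f=f_1\cdots f_{k+1},\qquad\Omega=\mathbb Z[u,1/f].$$
The $f_i$ are monic and pairwise comaximal in $\mathbb Z[u]$. So elements of $\Omega$ have partial fraction expansions over $\mathbb Z$. These expansions have polynomial size, since they solve integer linear systems of polynomial size.

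Define
$$\Lambda_d=\mathfrak o\otimes\Omega^{\otimes d},\qquad Q_d=Q_0\times\langle f_1,\dots,f_{k+1}\rangle^d\subset\Lambda_d^\times.$$
The ring $\Omega$ is free of finite rank over $\mathbb Z[f+f^{-1}]$. Thus $\Lambda_d$ is a $\mathbb Z[y_1,\dots,y_d]$-algebra that is free of some finite rank $q$. For a finitely generated $\Lambda_d$-module $M$, we size $M\rtimes Q_d$ by the size in $M$ plus the word length in $Q_d$.

**Proposition 6.1.** *For every finitely generated $\Lambda_d$-module $M$, the group $M\rtimes Q_d$ has $\mathsf P_k$.*

*Proof.* We first treat $M=\Lambda_d^e$, for all $e\ge1$, by induction on $d$.

*The case $d=0$.* The group $\mathfrak o^e\rtimes Q_0$ acts properly and cocompactly on a horosphere in $(\mathbb H^{e+1})^{k+2}$ whose centre lies in no proper join factor of the boundary. Such a horosphere is Lipschitz $k$-connected [LY1, Theorem B]. Hence distances and filling volumes in it are undistorted up to dimension $k+1$ [Y2, Theorem 1.3]. So the word length is bounded linearly in the size, and $\mathrm{FV}^j$ is polynomially bounded for $2\le j\le k$. Lemma 2.4 applies.

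*An action for the inductive step.* Let $V=\Lambda_{d-1}^e\otimes\Omega$. For $t\in\mathbb Z$, let $\Omega_{0,t}\subset\Omega$ consist of the rational functions of degree $\le t$. For $1\le i\le k+1$ put $\Omega_{i,t}=f_i^{-t}\,\mathbb Z[u,f_j^{-1}:j\ne i]$. Let $V_{i,t}=\Lambda_{d-1}^e\otimes\Omega_{i,t}$.

Let $T_i$ be the tree whose vertices at height $t$ are the cosets in $V/V_{i,t}$, each joined to its image at height $t+1$. Put $\delta_0=1$ and $\delta_i=\deg f_i$. Consider the hyperplane
$$H=\Bigl\{(t_0,\dots,t_{k+1})\in\mathbb R^{k+2}:\ \sum\delta_it_i=\sum\delta_i\Bigr\},$$
with the cell structure cut out by the integer cubes. Let $X\subset\prod T_i$ be its preimage under the height map.

The group $V\rtimes Q_d$ acts on $X$, and $\langle f_1,\dots,f_{k+1}\rangle$ acts freely and cocompactly on $H$. A cell of $X$ consists of an open cell of $H$ and of cosets $v_i+V_{i,\lfloor t_i\rfloor}$ for all $i$. After a translation we have $\lfloor t_i\rfloor=0$ for $i\ge1$, and then $\lfloor t_0\rfloor\ge0$. Add the polynomial part of $v_0$ and the principal parts of the $v_i$ at the $f_i$. This sum represents all the cosets at once.

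It follows that there are finitely many orbits of cells. It also follows that the size of a cell as a coset in the group is polynomially equivalent to the size of the data $(t_i,v_i)$. The stabilizers fix their cells pointwise and are conjugate to groups $\Lambda_{d-1}^{e'}\rtimes Q_{d-1}$. By Lemma 2.5, it remains to show that $C(X)\to\mathbb Z$ is polynomially exact below degree $k$.

*Exactness.* For $i\ge1$, the group $\Omega/\Omega_{i,t}$ has the basis $u^lf_i^{-s}$ with $s>t$ and $0\le l<\delta_i$. For $i=0$ it has the basis $u^s$ with $s>t$. So a vertex of $T_i$ at height $t$ is a finitely supported string of digits in positions $s>t$. The digits have polynomial size, by partial fractions.

For a nonzero string $w$, let $s(w)$ be the lowest position with a nonzero digit, and obtain $w'$ by setting this digit to zero. The elements $[0]$ and $[w]-[w']$, for $s(w)>t$, form a basis of $\mathbb Z[V/V_{i,t}]$. The change of basis is polynomial in both directions. In this basis,
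$$C(T_i)=C(\mathbb R)\oplus\bigoplus_wC\bigl((-\infty,s(w)],\{s(w)\}\bigr).$$
Consequently $C(X)$ is the sum of $C(H)$ and of complexes $C(Y,\partial Y)$, where
$$Y=H\cap\{t_i\le s_i\text{ for }i\in J\},\qquad\emptyset\ne J\subseteq\{0,\dots,k+1\}.$$
We may assume that $Y$ has interior points in $H$, since otherwise the summand is zero.

For $J'\subseteq J$ put $Y_{J'}=Y\cap\{t_i=s_i\text{ for }i\in J'\}$. The complexes $C(Y_{J'})$, placed in degree $\#J'$, resolve $C(Y,\partial Y)$ cell by cell. Each $Y_{J'}$ is a convex subcomplex of $H$. It is empty if $\#J'=k+2$. Otherwise it contains a vertex within distance $O(1+\max|s_i|)$ of the origin.

Cone to this vertex and apply the Federer–Fleming deformation theorem. This shows that $C(Y_{J'})\to\mathbb Z$ is polynomially exact, with bounds polynomial in the $s_i$. The same holds for $C(H)\to\mathbb Z$. So, on families and uniformly over the summands, $C(Y,\partial Y)$ is quasi-isomorphic to the complex with one generator in degree $\#J'$ for each $J'\subseteq J$ with $\#J'\le k+1$. This is the shifted augmented chain complex of a simplex, truncated above degree $k+1$. It is exact in degrees $\le k$. This finishes the case of free modules.

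*General modules.* We prove $\mathsf P_j$ for all $M$ by induction on $j\le k$. Choose a surjection $F\to M$ from a nonzero finitely generated free module. Put $G=M\rtimes Q_d$ and
$$G_p=(F\times_M\dots\times_MF)\rtimes Q_d\qquad(p+1\text{ factors}).$$
The fibre products are finitely generated modules. By Lemma 3.1(1), their sizes are equivalent to those induced from $F^{p+1}$.

The simplicial group $G_\bullet$ is the Čech nerve of $G_0\to G$, and this map has a polynomial set-theoretic section. The associated extra degeneracy contracts the rows of $U(G,G_\bullet)\to U(G)$. By Lemma 2.3, column $0$ is exact in degrees $\le k$, and the other columns are exact in degrees $\le j-1$. So $U(G)$ is exact in degrees $\le j$. ∎

### 6.2. Moving cycles by matrices

Let $R$ again be any quotient of $\mathbb Z[y_1,\dots,y_d]$, and write $\Gamma_n=\Gamma_n(R)$.

**Corollary 6.2.** *Fix $e\ge1$ and $k\ge1$, and let $n$ be large. For each fixed $s\in\Gamma_n$ and each finite mesh family $z$ of reduced $(k-1)$-cycles in $E\Gamma_e$, we have $sz\sim z$ in $E\Gamma_n$.*

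*Proof.* The elements $s$ with this property form a subgroup. It contains the lower right block $\Gamma_{n-e}$. Indeed, such an $s$ commutes with $\Gamma_e$, so the prism from $z$ to $sz=zs$ has finite mesh.

Put $R'=R\otimes_{\mathbb Z[y]}\Lambda_d\cong R^q$ and $G=R'^e\rtimes Q_d$. The action of $\Gamma_e$ on $R'^e$ commutes with that of $Q_d$. Identify $R'^e$ with the $e\times q$ matrices over $R$. We obtain a polynomial homomorphism from $G\rtimes\Gamma_e$ to the block upper triangular matrices in $\Gamma_{e+q}$. The image of $G$ contains the whole upper right block.

Let $s\in G$. We construct a homotopy $h$ between the identity and translation by $s$ on the simplices of $z$ and their faces. We require that $h(g_0,\dots,g_j)$ be supported on the cosets $Gg_0,\dots,Gg_j$.

Suppose that $h$ is defined below degree $j\le k-1$, and let $\sigma=(g_0,\dots,g_j)$. Translate the cycle $s\sigma-\sigma-h\partial\sigma$ by $g_0^{-1}$. It is then supported on $GZ$, where $Z=\{g_0^{-1}g_i\}$ is one of finitely many finite sets. The complex of tuples in $GZ$ is $G$-equivariantly chain homotopy equivalent to $C(EG)$, and $G$ has $\mathsf P_k$ by Proposition 6.1. So these cycles have polynomial fillings of finite mesh. Translating back defines $h\sigma$. Hence $sz\sim z$.

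Thus our subgroup contains the elementary matrices in positions $(i,j)$ with $i\le e<j\le e+q$. By the inverse transpose automorphism it also contains their transposes. Together with $\Gamma_{n-e}$ these generate a group containing $E_n(R)\Gamma_{n-e}$, which equals $\Gamma_n$ for large $n$. ∎

## 7. From the bar complex to filling functions

We now prove Theorem C. One implication is part of Lemma 2.3. For the other, assume that $\Gamma_n=\Gamma_n(R)$ has $\mathsf B_k$ for all large $n$. We prove $\mathsf P_k$ by induction on $k$.

### 7.1. Word length

Let $k=1$ and let $n\ge3$ be large. Every $r\in R$ is a sum of polynomially many terms $\pm2^ty^\alpha$ with $t+|\alpha|=O(|r|)$. Split such a monomial into halves and apply the relation $e_{ij}(ab)=[e_{il}(a),e_{lj}(b)]$ recursively. This shows that $e_{ij}(r)$ has polynomial word length in the elementary matrices with entries $1,y_1,\dots,y_d$.

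For $I=\Gamma_n\times\Gamma_n$, the family $(g,g')\mapsto[g,g']$ is a commutator in $\Gamma_n(R(I))$. So it lies in $E_n(R(I))$ by Section 3.3. Hence $[g,g']$ has word length polynomial in $|g|+|g'|$.

By $\mathsf B_1$, each $1$-simplex $[g]$ of $B\Gamma_n$ equals $c_g+\partial y_g$. Here $c_g$ is supported in a fixed finite set, and both chains have polynomial size. Read this identity in the abelianization of the free group on the set $\Gamma_n$. It gives a word of polynomial length, in letters of polynomial size, with all exponent sums zero. This word evaluates to $gw^{-1}$, where $w$ has polynomial length in the fixed finite set.

Repeated use of $xux^{-1}v=[x,u]uv$ writes the word as a product of polynomially many commutators of elements of polynomial size. So $g$ has polynomial word length in a fixed finite set. This is $\mathsf P_1$.

### 7.2. The action on the obstruction

Let $k\ge2$. Choose $e$ such that, for all $n\ge e-k$, the group $\Gamma_n$ has $\mathsf P_{k-1}$ and Proposition 3.4 applies. Fix $n>e$ so large that Corollary 6.2 applies and $\Gamma=\Gamma_n$ has $\mathsf B_k$.

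**Lemma 7.1.** *For every finite mesh family $(z_i)$ of reduced $(k-1)$-cycles in $E\Gamma$ and every family $(g_i)$ in $\Gamma$, we have $(g_iz_i)\sim(z_i)$.*

*Proof.* Suppose first that the $z_i$ lie in $E\Gamma_e$. By $\mathsf P_1$, write $g_i=s_1\cdots s_l$ in a fixed finite generating set, with $l$ polynomial in $|i|$. Then
$$g_iz_i-z_i=\sum_{t=1}^ls_1\cdots s_{t-1}(s_tz_i-z_i).$$
Corollary 6.2, applied to the finitely many generators, fills all summands with one polynomial bound and one finite mesh.

In general, apply Lemma 2.5 successively to $W_n(R),W_{n-1}(R),\dots,W_{e+1}(R)$. This is a fixed number of steps. It gives $z_i\sim\sum_ag_{ia}z_{ia}$ with $z_{ia}$ in $E\Gamma_e$. By the first case, both $(z_i)$ and $(g_iz_i)$ are equivalent to $(\sum_az_{ia})$. ∎

### 7.3. End of the proof

Let $h$ be the map of Lemma 2.3 in degrees $\le k-1$. For every family $c$ of $k$-chains in $E\Gamma$, the boundary of $c-h\partial c$ has finite mesh. So we can define
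$$o(c)=[c-h\partial c]\in H_kU(\Gamma).$$
This homomorphism vanishes on boundaries and on families of finite mesh. If $\partial c$ has finite mesh, then $o(c)=[c]$.

By Lemma 7.1 and the equivariance of $h$, we have $o(g\sigma-\sigma)=0$ for all families of elements $g$ and simplices $\sigma$. A family $(c_i)$ with zero image in $C_k(B\Gamma)$ is a sum of polynomially many terms $\pm(g_{ia}\sigma_{ia}-\sigma_{ia})$ of polynomial size. Apply the vanishing to the index set of pairs $(i,a)$, and add the fillings over $a$. This gives $o(c)=0$.

Thus $o$ factors through $U_k(1,\Gamma)$ modulo boundaries. It follows that $H_kU(\Gamma)\to H_kU(1,\Gamma)$ is injective. The target vanishes by $\mathsf B_k$, so $\Gamma$ has $\mathsf P_k$. This proves Theorem C. ∎

## 8. Application to polynomial rings

*Proof of Theorem B.* Let $R=A[x_1,\dots,x_m]$ and let $n$ be large. By Lemma 2.3, $\Gamma_n(A)$ has $\mathsf B_k$. By Theorem D, the complex $C(B\Gamma_n(R))/C(B\Gamma_n(A))$ has a polynomial contraction in degrees $\le k$. A linear map sends families supported in a finite set to families of the same kind. So $U(1,\Gamma_n(R))/U(1,\Gamma_n(A))$ is exact in degrees $\le k$. Hence $\Gamma_n(R)$ has $\mathsf B_k$ for all large $n$, and Theorem C applies. ∎

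*Proof of Theorem A.* We verify the hypothesis of Theorem B. It is trivial for a finite field.

Let $A=\mathcal O_S$ and $n\ge k+2$. The group $\mathrm{SL}_n(A)$ is of type $\mathrm F_\infty$ [BoS]. Its functions $\mathrm{FV}^j$ are polynomially bounded for $2\le j\le n-2$. This is [LY2] for rings of integers and [SW, Theorem 8.5] in general. By [LMR], the word length in $\mathrm{SL}_n(A)$ is bounded linearly by the sum of the logarithms of the matrix norms at the places of $S$. This sum is bounded linearly by our size.

By the unit theorem, $\mathrm{GL}_n(A)$ has a finite index subgroup $\mathrm{SL}_n(A)\times\mathbb Z^r$, where $\mathbb Z^r$ consists of scalar matrices, and the bound on word length extends to it. Type $\mathrm{FP}_k$ and polynomial filling pass to products with $\mathbb Z^r$ [SW, Theorem 6.1] and to commensurable groups. So $\mathrm{GL}_n(A)$ has $\mathsf P_k$ by Lemma 2.4.

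Theorem B now gives the assertion for $\mathrm{GL}_n(R)$, where $R=A[x_1,\dots,x_m]$. Since $R^\times=A^\times$, the group $\mathrm{SL}_n(R)$ is a direct factor of a finite index subgroup of $\mathrm{GL}_n(R)$. It therefore inherits $\mathsf P_k$. ∎

*Proof of the Corollary.* Let $h$ be as in Lemma 2.3, and put $s=1-\partial h-h\partial$. The map $s$ is polynomial and its image lies in finitely many orbits. So $\varphi\circ s$ is polynomially bounded for every equivariant cochain $\varphi$ of degree at most $k$.

For a cocycle $\varphi$ we have $\varphi=\varphi\circ s+\delta(\varphi\circ h)$. This proves surjectivity. If $\varphi=\delta\psi$ is polynomially bounded, then $\psi\circ s+\varphi\circ h$ is a polynomially bounded primitive. This proves injectivity. ∎

## References

[Å] H. Åberg, *Bieri–Strebel valuations (of finite rank)*, Proc. London Math. Soc. 52 (1986).

[As] M. Aschenbrenner, *Ideal membership in polynomial rings over the integers*, J. Amer. Math. Soc. 17 (2004).

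[BS] U. Bader and R. Sauer, *Higher Kazhdan property and unitary cohomology of arithmetic groups*, preprint, 2023.

[BNW] L. Bartholdi, M. Neuhauser and W. Woess, *Horocyclic products of trees*, J. Eur. Math. Soc. 10 (2008).

[BEW] M. Bestvina, A. Eskin and K. Wortman, *Filling boundaries of coarse manifolds in semisimple and solvable arithmetic groups*, J. Eur. Math. Soc. 15 (2013).

[BoS] A. Borel and J.-P. Serre, *Cohomologie d'immeubles et de groupes S-arithmétiques*, Topology 15 (1976).

[Br] K. S. Brown, *Finiteness properties of groups*, J. Pure Appl. Algebra 44 (1987).

[BMW] K.-U. Bux, A. Mohammadi and K. Wortman, *$\mathrm{SL}_n(\mathbb Z[t])$ is not $\mathrm{FP}_{n-1}$*, Comment. Math. Helv. 85 (2010).

[C+] L. Caniglia, G. Cortiñas, S. Danón, J. Heintz, T. Krick and P. Solernó, *Algorithmic aspects of Suslin's proof of Serre's conjecture*, Comput. Complexity 3 (1993).

[Ca] G. Carlsson, *On the algebraic K-theory of infinite product categories*, K-Theory 9 (1995).

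[CM] A. Connes and H. Moscovici, *Cyclic cohomology, the Novikov conjecture and hyperbolic groups*, Topology 29 (1990).

[EE] D. Eisenbud and E. G. Evans, *Generating modules efficiently: theorems from algebraic K-theory*, J. Algebra 27 (1973).

[Go] A. B. Goncharov, *Geometry of configurations, polylogarithms, and motivic cohomology*, Adv. Math. 114 (1995).

[Gr] D. Grayson, *Higher algebraic K-theory II (after Daniel Quillen)*, Lecture Notes in Math. 551, Springer, 1976.

[He] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).

[vdK] W. van der Kallen, *Homology stability for linear groups*, Invent. Math. 60 (1980).

[KW] D. Kasprowski and C. Winges, *Shortening binary complexes and commutativity of K-theory with infinite products*, Trans. Amer. Math. Soc. Ser. B 7 (2020).

[Kö] R. Köhl, *Filling functions of S-arithmetic groups over global fields: the Bux–Wortman conjecture*, arXiv:2612.48275.

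[KM] P. H. Kropholler and J. Mullaney, *Cohomological finiteness conditions for a class of metabelian groups*, arXiv:1208.1083.

[LY1] E. Leuzinger and R. Young, *The distortion dimension of $\mathbb Q$-rank 1 lattices*, Geom. Dedicata 187 (2017).

[LY2] E. Leuzinger and R. Young, *Filling functions of arithmetic groups*, Ann. of Math. 193 (2021).

[LMR] A. Lubotzky, S. Mozes and M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

[Q1] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, Springer, 1973.

[Q2] D. Quillen, *Characteristic classes of representations*, Lecture Notes in Math. 551, Springer, 1976.

[RW] O. Randal-Williams and N. Wahl, *Homological stability for automorphism groups*, Adv. Math. 318 (2017).

[RS] U. Rehmann and C. Soulé, *Finitely presented groups of matrices*, Lecture Notes in Math. 551, Springer, 1976.

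[SW] R. Sauer and J. Weis, *Polynomial homological Dehn functions from non-proper actions*, arXiv:2606.25897.

[Sh] Y. Shalom, *Bounded generation and Kazhdan's property (T)*, Publ. Math. IHÉS 90 (1999).

[Su] A. A. Suslin, *On the structure of the special linear group over polynomial rings*, Math. USSR-Izv. 11 (1977).

[Va] L. N. Vaserstein, *On the stabilization of the general linear group over a ring*, Math. USSR-Sb. 8 (1969).

[Y1] R. Young, *The Dehn function of $\mathrm{SL}(n;\mathbb Z)$*, Ann. of Math. 177 (2013).

[Y2] R. Young, *Lipschitz connectivity and filling invariants in solvable groups and buildings*, Geom. Topol. 18 (2014).
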